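\documentclass[secthm, 10pt]{elsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\gH}{\mathsf{H}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\br}[1]{\overline{#1}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\begin{document}

\begin{frontmatter}

\title{Dense groups of quaternions and the navigation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be an element of $SU(2)$ and let $0<\epsilon<1/2$. We show that an
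ancilla-free Clifford$+T$ circuit with $O(\log(1/\epsilon))$ gates which
approximates $g$ to within $\epsilon$ can be found in expected polynomial
time. No unproved hypothesis is used. The same method finds paths of
logarithmic length in the Ramanujan graphs of Lubotzky, Phillips, and Sarnak.
It also solves the quaternion $\ell$-isogeny path problem for
$p\equiv 3 \pmod 4$ without the generalized Riemann hypothesis.
\end{abstract}

\end{frontmatter}

\section*{Introduction}

Let $\ell$ be a prime, chosen once and for all. Call an integer $b$
\emph{admissible} if either $b=1$ and $\ell$ is odd, or $b\ne\ell$ is a prime
congruent to $3$ modulo $4$. For such $b$ let
$$ B=\QQ(i)\oplus\QQ(i)j, \qquad j^2=-b, \quad ji=-ij. $$
This is a definite quaternion algebra, with reduced norm
$\Nrd(u+wj)=|u|^2+b|w|^2$ and absolute value $|x|=\Nrd(x)^{1/2}$. Put
$\Lambda=\ZZ[i]\oplus\ZZ[i]j$ and
$$ \Gamma=\{\gamma\in\Lambda[1/\ell] \: : \: \Nrd(\gamma)=1\}. $$
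The \emph{height} of $\gamma\in\Gamma$ is the least $k\ge 0$ with
$\ell^k\gamma\in\Lambda$. When $b=p$ is prime, $\Gamma$ has finite index in the
group of norm $1$ units of $\mathrm{End}(E)[1/\ell]$, where $E$ is the
supersingular curve $y^2=x^3+x$ over $\br{\FF}_p$.

The group $\Gamma$ is dense in $SU(2)$, and it maps onto $SL_2(\FF_N)$ for
every prime $N\nmid 2b\ell$. The \emph{navigation problem} asks for a fast
algorithm which, given a target in one of these groups, finds an element of
$\Gamma$ of logarithmic height that approximates it or maps to it.

We say that something can be found \emph{efficiently} if it is produced by a
probabilistic algorithm whose output is always correct, and whose expected
running time is polynomial in the length of the input and in
$\log(1/\epsilon)$. Complex numbers are given by rational approximations.
Implied constants depend at most on $\ell$. Let
$$ \gH=\frac{1}{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}, \qquad
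\gT=\begin{pmatrix}1&0\\0&e^{\pi i/4}\end{pmatrix} $$
be the usual generators of the Clifford$+T$ group. Our main result is the
following.

\begin{thm}\label{thm:gates}
Given $g\in SU(2)$ and $0<\epsilon<1/2$, one can efficiently find a word in
$\gH$ and $\gT$ of length $O(\log(1/\epsilon))$ whose value is within
$\epsilon$ of $g$ in the operator norm.
\end{thm}

The problem has two other well-known forms. For $\ell\equiv 1\pmod 4$ and
$b=1$, let $\Sigma$ be the set of the $\ell+1$ elements of $1+2\Lambda$ with
norm $\ell$ and positive real part. For a prime $N\nmid 2\ell$, the graph
$X^{\ell,N}$ of \cite{LPS} is the Cayley graph, with respect to $\Sigma$, of
the subgroup of $(\Lambda/N)^\times/\FF_N^\times\cong PGL_2(\FF_N)$ generated
by $\Sigma$.

\begin{thm}\label{thm:LPS}
Given $N$ and two vertices of $X^{\ell,N}$, one can efficiently find a path of
length $O(\log N)$ between them.
\end{thm}

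\begin{thm}\label{thm:KLPT}
Let $b=p\ne\ell$ be a prime congruent to $3$ modulo $4$. Given bases of a
maximal order $\cO\subset B$ and of a nonzero left $\cO$-ideal $I$, one can
efficiently find $x\in B^\times$ such that $Ix$ is an integral ideal of norm
$\ell^k$, with $k=O(\log p)$.
\end{thm}

All three theorems are deduced from the next one, in which the target lies in
a torus, and from its corollary.

\begin{thm}\label{thm:torus}
Suppose we are given an admissible $b$, a positive integer $M$ prime to
$2b\ell$, an element $t\in\ZZ[i]$ with $|t|^2\equiv 1\pmod M$, an element
$\zeta\in\QQ(i)$ with $|\zeta|=1$, and $0<\epsilon<1$. Then one can efficiently
find $\gamma\in\Gamma\setminus\QQ(i)$ of height $O(\log(2bM/\epsilon))$ such
that
$$ \gamma\equiv t \pmod M, \qquad |\gamma-\zeta|<\epsilon. $$
If $\ell$ is odd, then $\gamma\equiv 1\pmod 2$.
\end{thm}

\begin{cor}\label{cor:lift}
There is a constant $c$, depending only on $\ell$, with the following property.
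Given an admissible $b$, a prime $N>(2b)^c$, and an element $g\in\Lambda/N$ of
norm $1$, one can efficiently find $\gamma\in\Gamma$ of height $O(\log N)$ with
$\gamma\equiv g\pmod N$. If $\ell$ is odd, then $\gamma\equiv 1\pmod 2$.
\end{cor}

Let us place these statements among earlier results. Counting words shows that
the order of growth in Theorem~\ref{thm:gates} cannot be improved. That words
of this length exist follows from a spectral gap \cite{HRC}; the difficulty is
to find them. The Solovay--Kitaev algorithm finds words of length
$O(\log^{\alpha}(1/\epsilon))$ for any $\alpha>3$ \cite{KSV}, and Kuperberg
\cite{Kuperberg} lowered the threshold to $1.4404\ldots$. Both algorithms work
for arbitrary gate sets. For Clifford$+T$ gates, Kliuchnikov, Maslov, and Mosca
\cite{KMMancilla} reached $\alpha=1$ by adding ancillary qubits. Selinger
\cite{Selinger} and Ross and Selinger \cite{RS} reached it without ancillas,
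but their running times rest on hypotheses about primes in sparse sequences;
see also \cite{PS}. To our knowledge, Theorem~\ref{thm:gates} is the first
unconditional ancilla-free result with $\alpha=1$ for any universal gate set.

The algorithms for paths in $X^{\ell,N}$ due to Petit, Lauter, and Quisquater
\cite{PLQ} and to Sardari \cite{Sardari} rest on hypotheses of the same kind.
The problem in Theorem~\ref{thm:KLPT} is the quaternionic form of finding an
isogeny of $\ell$-power degree between two supersingular curves. It was solved
heuristically by Kohel, Lauter, Petit, and Tignol \cite{KLPT}, and under the
generalized Riemann hypothesis by Wesolowski \cite{Wesolowski}. Those two
papers allow all $p$, whereas we treat only $p\equiv 3\pmod 4$. Our constants
are effective, but they are much larger than those of the heuristic algorithms.

One step of the proof resembles an argument of Behrens and Lawson \cite{BL}, who showed
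that the norm $1$ units of $\mathrm{End}(E)[1/\ell]$ are dense in the norm $1$
subgroup of the Morava stabilizer group. They begin by writing down the minimal
polynomial of the element they want. Congruences on its coefficients control
the finite prime, and a large power of $\ell$ in the denominator satisfies the
condition at the real place. An existence theorem then supplies an element with
that polynomial. We also choose minimal polynomials first: for
$\gamma=\ell^{-k}(u+wj)$, choosing $u$ amounts to choosing those of $\gamma$
and $i\gamma$. The existence theorem must now be replaced by a solution of
$$ b|w|^2=\ell^{2k}-|u|^2, $$
and for this we need to factor the right-hand side. The group with $b=3$ and
$\ell=2$, which is one of those studied in \cite{BL}, embeds in the
Clifford$+T$ group. This allows us to work over $\QQ$ throughout.

The same equation is at the center of \cite{PLQ}, \cite{KLPT}, and
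\cite{Selinger}. There one samples $u$ until the right-hand side is a known
factor times a prime, and this is where the hypotheses enter. We instead sample
a prime $d$, then sample $u$ so that $d$ divides the right-hand side, and ask
that the remaining factor be prime. The factorization is still known when a
trial succeeds. The number of successes is now a bilinear sum, which can be
estimated by the dispersion method. Linnik \cite{Linnik} used that method for
the equation $n=p_1p_2+x^2+y^2$, and we need a version which is uniform in a
modulus and in a narrow sector.

Section~\ref{sec:det} counts integer matrices of given determinant.
Section~\ref{sec:primes} uses this count to show that products of two primes
occur often enough. The algorithms are given in Section~\ref{sec:proofs}.

\section{Integer matrices of given determinant}\label{sec:det}

The estimate in this section is of a classical kind; compare \cite{DFI} and
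\cite{HB}. We include a proof because we need polynomial dependence on every
parameter.

Consider an equation $P(\xx)=0$ in four integer variables, a smooth weight
$\Psi$ on $\RR^4$, and a residue class $\cC\subset\ZZ^4$. Let $\sigma_\infty$
be the density at $0$ of the image under $P$ of the measure $\Psi\,d\xx$. For a
prime $q$, let $\sigma_q$ be the density at $0$ of the image under $P$ of Haar
measure on $\ZZ_q^4$, restricted to the closure of $\cC$. We call
$\sigma_\infty\prod_q\sigma_q$ the \emph{expected count}. It is additive in
$\Psi$ and over disjoint unions of classes. By the product formula, it is
unchanged by an invertible rational affine substitution, and by multiplying $P$
by a nonzero rational number.

We write $\xx=(x,v,c,y)$ and $\det\xx=xy-vc$, and we let $\|\xx\|$ be the
maximum norm. We write $\tau$ for the divisor function, $\ee(t)$ for
$e^{2\pi it}$, and $\mathfrak c_f(t)$ for the Ramanujan sum of modulus $f$, so
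that $|\mathfrak c_f(t)|\le (f,t)$. For Kloosterman sums we use Weil's bound
\cite[Cor.~11.12]{IK}
$$ |S(\alpha,\beta;m)|\le\tau(m)\,(\alpha,\beta,m)^{1/2}m^{1/2}. $$

\begin{prop}\label{prop:det}
Let $X,Z\ge 2$, let $h$ be an integer with $0<|h|\le X^2$, and let $\cC$ be a
residue class modulo $Q$. Suppose that $\Psi$ is supported where
$X/Z\le\|\xx\|\le X$, and that its derivatives of order $e$ are $O((Z/X)^e)$
for $0\le e\le 3$. Then
$$ \sum_{\xx\in\cC,\ \det\xx=h}\Psi(\xx)
=\sigma_\infty\prod_q\sigma_q+O\big((QZ)^{A_1}X^{8/5}\big), $$
where $A_1$ is an absolute constant.
\end{prop}

\begin{pf*}{Proof.}
Signed permutations of the entries which preserve the determinant can move any
entry to the position of $c$. After applying a partition of unity which is
homogeneous of degree $0$, we may therefore assume that $|c|\ge X/2Z$ on the
support of $\Psi$. Let $\cC$ be the class of $(x_0,v_0,c_0,y_0)$.

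Fix $c\equiv c_0\pmod Q$, and put $m=Q|c|$ and $h'=h+v_0c$. The points with
this value of $c$ correspond to the pairs $(x,y)$ satisfying
\begin{equation}\label{eq:pairs}
(x,y)\equiv(x_0,y_0)\pmod Q, \qquad xy\equiv h'\pmod m.
\end{equation}
They carry the weight $\Psi_c(x,y)=\Psi(x,(xy-h)/c,c,y)$. By Poisson summation
their contribution is
$$ m^{-2}\sum_{\xi,\eta\in\ZZ}K_c(\xi,\eta)\,\widehat{\Psi}_c(\xi/m,\eta/m), $$
where $K_c(\xi,\eta)$ is the sum of $\ee((\xi x+\eta y)/m)$ over the solutions
of (\ref{eq:pairs}) modulo $m$.

\vspace{8pt}\noindent
\emph{The nonzero frequencies.}
Let $\mu=\max(|\xi|,|\eta|)\ge 1$. We have
$\partial_x^3\Psi_c,\,\partial_y^3\Psi_c\ll(Z^2/X)^3$ and $m\le QX$. Three
integrations by parts give
$$ \widehat{\Psi}_c(\xi/m,\eta/m)\ll X^2(QZ^2/\mu)^3. $$
Detect the first condition in (\ref{eq:pairs}) with additive characters. Then
$K_c(\xi,\eta)$ becomes an average, with coefficients of absolute value $1$, of
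sums
$$ \sum_{xy\equiv h'\ (m)}\ee\Big(\frac{\xi'x+\eta'y}{m}\Big)
=\sum_{e\mid(\eta',h',m)}e\,S\Big(\xi',\frac{h'\eta'}{e^2};\frac me\Big) $$
with $(\xi',\eta')\equiv(\xi,\eta)\pmod c$. The identity comes from sorting the
terms by $e=(x,m)$. By Weil's bound, the term with index $e$ is at most
$$ \tau(m)m^{1/2}(e\xi',h'\eta'/e,m)^{1/2}
\le\tau(m)m^{1/2}(h',m)^{1/2}(\xi',\eta',m)^{1/2}. $$
Since $(h',m)\le Q(h,c)$ and $(\xi',\eta',m)\le Q\mu$, we obtain
$$ |K_c(\xi,\eta)|\le Q\,\tau(m)^2\big(m\,(h,c)\,\mu\big)^{1/2}. $$
The sum of $\mu^{-5/2}$ over $(\xi,\eta)\ne(0,0)$ converges, and
$\sum_{0<|c|\le X}(h,c)\le 2X\tau(h)$. With the divisor bound, it follows that
the nonzero frequencies contribute $O((QZ)^{O(1)}X^{8/5})$ in total.

\vspace{8pt}\noindent
\emph{The zero frequency.}
The remaining terms sum to $\sum_c\rho(c)I(c)$. Here
$I(c)=|c|^{-1}\iint\Psi_c$, while $\rho(c)=|c|m^{-2}K_c(0,0)$ for
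$c\equiv c_0\pmod Q$ and $\rho(c)=0$ otherwise. We have
$$ \int I=\sigma_\infty\ll ZX^2, \qquad \int|I'|\ll Z^3X. $$
For $f\ge 1$, let $\lambda_f(c)$ be the mean over $(x,v,y)\in\ZZ^3$ of the
periodic function
$$ 1_{\cC}(x,v,c,y)\,\mathfrak c_f(xy-vc-h). $$
Averaging over $v$ gives zero unless $f\mid Qc$. When $f\mid Qc$, it replaces
$v$ by $v_0$ and contributes a factor $1/Q$. Since
$\sum_{f\mid m}\mathfrak c_f(t)$ is $m$ if $m\mid t$ and is $0$ otherwise, this
shows that
$$ \rho(c)=\sum_{f\le QX}\lambda_f(c) \qquad (0<|c|\le X). $$
In the same way, averaging over $x$ restricts $y$ to the integers with
$f\mid Qy$, which have density at most $Q/f$. For such $y$ and $c$ we have
$(f,x_0y-v_0c-h)\le Q(f,h)$. Therefore
$$ |\lambda_f(c)|\le (f,h)/f. $$

The function $\lambda_f$ has period $fQ$, and it vanishes outside at most $Q^2$
classes modulo $fQ$. So its mean $\mathfrak a_f$ satisfies
$|\mathfrak a_f|\le Q(f,h)/f^2$. Comparing the sum over each class with an
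integral gives
$$ \sum_c\lambda_f(c)I(c)=\mathfrak a_f\,\sigma_\infty+O\big(Q^2Z^3X\,(f,h)/f\big). $$
Now sum over $f\le QX$, using
$$ \sum_{f\le Y}\frac{(f,h)}{f}\le\tau(h)(1+\log Y), \qquad
\sum_{f>Y}\frac{(f,h)}{f^2}\le\frac{2\tau(h)}{Y}. $$
The result is $\sigma_\infty\sum_{f\ge 1}\mathfrak a_f$, with an acceptable
error. Finally, $\sum_{f\mid F}\mathfrak a_f$ is $F$ times the density of the
set of $\xx\in\cC$ with $\det\xx\equiv h\pmod F$. Letting $F$ run through the
factorials, we find that $\sum_f\mathfrak a_f=\prod_q\sigma_q$.
\qed \end{pf*}

\section{A second moment estimate for products of two primes}\label{sec:primes}

In this section $b$, $M$, $t$, $\zeta$, and $\epsilon$ are as in
Theorem~\ref{thm:torus}. We use two constants which are fixed below: an
absolute constant $A$, and a constant $z_0$ which is large in terms of $\ell$.
The implied constants in this section do not depend on $z_0$.

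Let $z=\max(z_0,\lceil\log(bM/\epsilon)\rceil)$, and let $W$ be the product of
the primes $q\le z$ which do not divide $2bM\ell$. Put $\iota=2$ if $\ell$ is
odd, and $\iota=1$ if $\ell=2$. Define
$$ C=b(\iota MW)^2, \quad L=4\ell, \quad
\delta=\lceil 100/\epsilon^2\rceil^{-1}, \quad
\Delta=C/\delta, \quad D=\Delta^4. $$
Let $n=\ell^{2k}$ be the least even power of $\ell$ with $n\ge D^A$, and put
$R=n/(\Delta D)$, so that $CDR=\delta n$. Every prime $q\le z$ divides $CL$.
Absorbing the small primes into the modulus in this way is the ``$W$-trick'' of
\cite{GT}. Chebyshev's estimates give
\begin{equation}\label{eq:sizes}
z\ll\log D\ll\log n\ll z.
\end{equation}

\begin{lem}\label{lem:base}
One can efficiently find $u_0\in\ZZ[i]$ with the following properties.
\begin{enumerate}
\item $u_0$ is not divisible by any rational prime dividing $CL$.
\item $m_0=(n-|u_0|^2)/C$ is an integer, prime to $\ell$, with
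$m_0\equiv 1\pmod 4$.
\item $u_0\equiv\ell^kt\pmod M$, and $u_0\equiv 1\pmod 2$.
\end{enumerate}
\end{lem}

\begin{pf*}{Proof.}
We use the Chinese remainder theorem. Take
$u_0\equiv\ell^kt(3-|t|^2)/2\pmod{M^2}$ and $u_0\equiv\ell^k\pmod{bW^2}$. Then
$|u_0|^2\equiv n\pmod{bM^2W^2}$.

If $\ell=2$, take $u_0\equiv 1\pmod 8$. In this case $C\equiv 3\pmod 4$ and
$Cm_0\equiv-1\pmod 4$.

If $\ell$ is odd, take $u_0\equiv 1\pmod\ell$. Choose $u_0$ modulo $16$ so that
$u_0\equiv 1\pmod 2$ and $|u_0|^2\equiv n-C\pmod{16}$. This is possible because
$n-C\equiv 1\pmod 4$, and the norms of $1$, $1+2i$, $3$, $3+2i$ are $1$, $5$,
$9$, $13$. As $C/4$ is odd, we get $m_0\equiv 1\pmod 4$.
\qed \end{pf*}

For $y\in\ZZ[i]$ put $u(y)=u_0+CLy$ and
\begin{equation}\label{eq:F}
F(y)=\frac{n-|u(y)|^2}{C}
=m_0-2L\Big(\re(\br{u}_0y)+\frac{CL}{2}|y|^2\Big).
\end{equation}
If $q\mid CL$, the expression in parentheses reduces modulo $q$ to a nonzero
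linear form. By Hensel's lemma we conclude:
\begin{equation}\label{eq:uniform}
\text{for $q\mid CL$, the values of $F$ on $\ZZ_q^2$ are uniformly distributed
in $m_0+2L\ZZ_q$.}
\end{equation}

Fix a smooth function $\omega:\RR\rightarrow[0,1]$ which is supported in
$[1/2,3]$ and equals $1$ on $[1,2]$. Define
$$ \beta(u)=\omega\big(\arg(u/\zeta)/\delta\big), \qquad
a(m)=\sum_{F(y)=m}\beta(u(y)), $$
and put
$$ \kappa=\frac{\delta}{CL}\int\omega, \qquad R_0=\frac{R}{2L}\int\omega^2. $$
In polar coordinates one sees that
\begin{equation}\label{eq:real}
\text{$F$ carries the measure $\beta(u(y))\,dy$ to $\frac{\kappa}{2L}\,dm$ on
$(-\infty,n/C)$.}
\end{equation}
Thus $\kappa\asymp 1/\Delta$ is the mean value of $a(m)$ on the progression
$m\equiv m_0\pmod{2L}$.

Let $\cD$ be the set of primes $d\equiv 1\pmod{2L}$ in $[D,2D]$. They do not
divide $CLn$, and $|\cD|\asymp D/\log D$. Let $\cB$ be the square in
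$\mathbb{C}$ with center $\zeta\sqrt n$, side $20\delta\sqrt n$, and edges
parallel to the axes. For $d\in\cD$, the function
\begin{equation}\label{eq:weight}
u\mapsto\beta(u)\,\omega\Big(\frac{n-|u|^2}{CdR}\Big)
\end{equation}
is supported in $\cB$. Indeed, on its support $|\arg(u/\zeta)|\le 3\delta$ and
$0<1-|u|^2/n\le 6\delta$. Its derivatives of order $e\le 3$ are
$O((\delta\sqrt n)^{-e})$.

In what follows, sums over $r$ run through the integers
$r\equiv m_0\pmod{2L}$. Note that $a(rd)=0$ for all other integers $r$.

\begin{lem}\label{lem:moments}
If $A$ is large enough, then for $d\in\cD$ and for distinct $d_1,d_2\in\cD$ we
have
\begin{align}
\sum_r\omega(r/R)^2a(rd) & =\kappa R_0\big(1+O(1/D)\big), \label{eq:first}\\
\sum_r\omega(r/R)^2a(rd_1)a(rd_2) & \le\kappa^2R_0
\Big(\sum_{\substack{e\mid d_1-d_2\\ (e,CL)=1}}\frac1e+O(1/D)\Big).
\label{eq:second}
\end{align}
\end{lem}

\begin{pf*}{Proof.}
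The left side of (\ref{eq:first}) is the sum of
$\beta(u(y))\,\omega(F(y)/dR)^2$ over those $y$ with $|u(y)|^2\equiv n\pmod d$.
As $d\equiv 1\pmod 4$, these $y$ fill $d-1$ of the $d^2$ classes modulo $d$.
Replace the sum over each class by an integral, and apply (\ref{eq:real}). We
obtain
$$ \frac{d-1}{d^2}\cdot\frac{\kappa}{2L}\cdot dR\int\omega^2+O(\sqrt n+D)
=\kappa R_0\Big(1-\frac1d\Big)+O(\sqrt n+D). $$
Since $\kappa R_0\gg n/D^2$, this proves (\ref{eq:first}) for large $A$.

The left side of (\ref{eq:second}) counts the solutions
$(y_1,y_2)\in\ZZ[i]^2$ of
$$ P(y_1,y_2)=d_2F(y_1)-d_1F(y_2)=0, $$
with the weight $\prod_{s=1,2}\beta(u(y_s))\,\omega(F(y_s)/d_sR)$. Write
$u_s=u(y_s)$, and choose $\pi_s\in\ZZ[i]$ with $|\pi_s|^2=d_s$. Put
$U_1=\pi_2u_1$ and $U_2=\pi_1u_2$, and let
$$ \xx=\big(\re(U_1+U_2),\ \im(U_2-U_1),\ \im(U_1+U_2),\ \re(U_1-U_2)\big). $$
Then
$$ \det\xx=d_2|u_1|^2-d_1|u_2|^2=h-CP(y_1,y_2), \qquad h=n(d_2-d_1). $$
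The map $(y_1,y_2)\mapsto\xx$ is an affine bijection onto a coset of a lattice
of index $Q=4d_1d_2(CL)^4$. This coset is a union of at most $Q^4$ classes
modulo $Q$. By the remarks on (\ref{eq:weight}), the weight satisfies the
hypotheses of Proposition~\ref{prop:det} with $X=3\sqrt{Dn}$ and $Z=1/\delta$.
Hence our sum differs from the expected count by $O(D^{A_2}n^{4/5})$, for an
absolute constant $A_2$. We have $\kappa^2R_0\gg n/D^2$, so this error is
$O(\kappa^2R_0/D)$ once $A\ge 5(A_2+3)$. We now fix $A$.

It remains to bound the expected count, which we compute in the variables
$(y_1,y_2)$. By (\ref{eq:real}),
$$ \sigma_\infty=\Big(\frac{\kappa}{2L}\Big)^2R\int\omega^2=\frac{\kappa^2R_0}{2L}. $$
Suppose that $q\mid CL$. Then $d_1$ and $d_2$ are units at $q$, and they are
congruent modulo $2L$. By (\ref{eq:uniform}), the values of $P$ are uniformly
distributed in $2L\ZZ_q$. Therefore $\prod_{q\mid CL}\sigma_q=2L$.

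For $q\nmid CL$ we may use $(u_1,u_2)$ as coordinates, and the equation becomes
$d_2|u_1|^2-d_1|u_2|^2=h$. If $q=d_1$, it reduces modulo $q$ to the smooth
equation $|u_1|^2=n$, so that $\sigma_q=1-1/q$. The same value is obtained for
$q=d_2$. For all other $q\nmid CL$, the quadratic form is unimodular with square
discriminant, so it is equivalent over $\ZZ_q$ to the determinant. Counting
matrices in Hermite normal form gives
$$ \sigma_q=(1-q^{-2})\sum_{e=0}^{v_q(h)}q^{-e}, \qquad v_q(h)=v_q(d_1-d_2). $$
Multiplying these densities together yields (\ref{eq:second}).
\qed \end{pf*}

Define
$$ \nu(r)=\sum_{d\in\cD}a(rd), $$
and let $\cP$ be the set of primes $r\equiv m_0\pmod{2L}$ in $[R,2R]$.

\begin{prop}\label{prop:primes}
If $z_0$ is large enough, then
$$ \sum_{r\in\cP}\nu(r)\gg\frac{\kappa|\cD|R}{\log n}. $$
\end{prop}

\begin{pf*}{Proof.}
We estimate the variance
$$ V=\sum_r\omega(r/R)^2\big(\nu(r)-\kappa|\cD|\big)^2 $$
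by expanding the square. First, $\sum_r\omega(r/R)^2=R_0(1+O(1/D))$. Next, for
$0<m<n/C$, the number $a(m)$ is at most the number of representations of
$n-Cm$ as a sum of two squares. This is $O(D^{1/20})$, because $n\ll D^A$ and
$A$ is fixed. So the diagonal terms $d_1=d_2$ contribute
$$ O\big(|\cD|R_0D^{1/10}\big)=O\big(\kappa^2|\cD|^2R_0D^{-1/3}\big). $$
Apply Lemma~\ref{lem:moments} to the other terms. The main terms, including the
term $e=1$ of (\ref{eq:second}), add up to at most $0$. We are left with
$$ V\ll\kappa^2R_0\Big(|\cD|^2D^{-1/3}+\sum_{e>1,\ (e,CL)=1}\frac{E(e)}{e}\Big), $$
where $E(e)$ is the number of pairs $d_1\ne d_2$ in $\cD$ with
$d_1\equiv d_2\pmod e$.

For $e\le\sqrt D$, the Brun--Titchmarsh inequality \cite[Thm.~6.6]{IK} gives
$E(e)\ll|\cD|^2/\varphi(e)$. For $e>\sqrt D$ we use the trivial bound
$E(e)\le 2|\cD|D/e$, and these terms contribute $O(|\cD|^2D^{-1/3})$. An
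integer prime to $CL$ has no prime factor $q\le z$, so
$$ \sum_{e>1,\ (e,CL)=1}\frac{1}{e\varphi(e)}
\le\prod_{q>z}\big(1+O(q^{-2})\big)-1\ll\frac{1}{z\log z}. $$
Together with (\ref{eq:sizes}), these bounds give
$$ V\ll\frac{\kappa^2|\cD|^2R}{z\log z}. $$

The modulus $2L$ is fixed and $m_0$ is prime to it. The prime number theorem
for this progression gives $|\cP|\gg R/\log n\gg R/z$. By the Cauchy--Schwarz
inequality,
$$ \sum_{r\in\cP}\big|\nu(r)-\kappa|\cD|\big|\le(|\cP|V)^{1/2}
\ll\frac{\kappa|\cD||\cP|}{\sqrt{\log z}}. $$
For $z_0$ large, the left side is at most $\frac12\kappa|\cD||\cP|$. Thus
$\sum_{r\in\cP}\nu(r)\ge\frac12\kappa|\cD||\cP|$, as required.
\qed \end{pf*}

\section{Proof of Theorems~\ref{thm:gates}--\ref{thm:torus} and
Corollary~\ref{cor:lift}}\label{sec:proofs}

The following tasks can be carried out efficiently: testing primality
\cite{AKS}, taking square roots in a finite field, and writing a prime
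congruent to $1$ modulo $4$ as a sum of two squares \cite{RabinShallit}. We use
them without further comment.

\begin{pf*}{Proof of Theorem~\ref{thm:torus}.}
Fix $z_0$ as in Proposition~\ref{prop:primes}, and compute the parameters of
Section~\ref{sec:primes} and the element $u_0$. Repeat the following trial
until it succeeds.
\begin{enumerate}
\item Choose $d\in\cD$ uniformly, by testing random integers in $[D,2D]$.
\item Choose uniformly one of the $d-1$ classes $u_1\in\ZZ[i]/d$ with
$|u_1|^2\equiv n\pmod d$. Under an isomorphism
$\ZZ[i]/d\cong\FF_d\times\FF_d$, these are the pairs $(s,n/s)$.
\item Choose $u$ uniformly among the Gaussian integers in $\cB$ which are
congruent to $u_0$ modulo $CL$ and to $u_1$ modulo $d$.
\item Put $r=(n-|u|^2)/(Cd)$. The trial succeeds if $r$ is a positive prime.
\end{enumerate}
In step (3) the real and imaginary parts of $u$ range over arithmetic
progressions, so each trial is efficient. By (\ref{eq:F}), $r$ is an integer
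congruent to $1$ modulo $4$.

There are $O(\delta^2n/(DC)^2)$ choices in step (3). Each possible pair $(d,u)$
therefore occurs with probability
$$ \gg\frac{1}{|\cD|D}\cdot\frac{(DC)^2}{\delta^2n}. $$
Every pair which contributes to $\sum_{r\in\cP}\nu(r)$ has $u\in\cB$, is
successful, and has weight at most $1$. By Proposition~\ref{prop:primes}, the
number of successful pairs is
$$ \gg\frac{\kappa|\cD|R}{\log n}\gg\frac{|\cD|\,\delta^2n}{C^2D\log n}. $$
So a trial succeeds with probability $\gg 1/\log n$, and the expected number of
trials is $O(\log n)$.

After a success, find $\pi,\pi'\in\ZZ[i]$ with $|\pi|^2=d$ and $|\pi'|^2=r$.
Put
$$ w=\iota MW\pi\pi', \qquad \gamma=\ell^{-k}(u+wj). $$
Then $b|w|^2=Cdr=n-|u|^2$, so $\gamma\in\Gamma$, and $w\ne 0$. By
(\ref{eq:sizes}), the height of $\gamma$ is $O(z)=O(\log(2bM/\epsilon))$. The
congruences for $\gamma$ follow from Lemma~\ref{lem:base}, since $\iota M$
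divides $w$. Finally, $u\in\cB$ gives $|u/\sqrt n-\zeta|\le 15\delta$. Hence
$b|w|^2/n=1-|u|^2/n\le 30\delta$, and
$$ |\gamma-\zeta|^2\le 225\delta^2+30\delta<\epsilon^2. $$
\qed \end{pf*}

\begin{pf*}{Proof of Theorem~\ref{thm:gates}.}
Take $\ell=2$ and $b=3$. The number $\xi=1+i\sqrt2$ has $|\xi|^2=3$, so
$$ u+wj\mapsto\begin{pmatrix}u&-w\xi\\ \br{w}\,\br{\xi}&\br{u}\end{pmatrix} $$
is an embedding of $B$ in $M_2(\mathbb{C})$. It carries $|\cdot|$ to the
operator norm. An element of $\Gamma$ of height $k$ goes to a matrix in $SU(2)$
with entries in $2^{-k}\ZZ[e^{\pi i/4}]$. By the exact synthesis theorem of
Kliuchnikov, Maslov, and Mosca \cite{KMMexact}, every unitary $2\times 2$
matrix with such entries is a word in $\gH$ and $\gT$ of length $O(k+1)$, and
the word can be computed in time polynomial in $k$.

Let $Z(\zeta)$ be the diagonal matrix with entries $\zeta$ and $\br{\zeta}$.
Computing Euler angles, we find $\zeta_1,\zeta_2,\zeta_3\in\QQ(i)$ of absolute
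value $1$ and of length $O(\log(1/\epsilon))$ such that
$$ \big\|g-Z(\zeta_1)\,\gH\,Z(\zeta_2)\,\gH\,Z(\zeta_3)\big\|<\epsilon/4. $$
Theorem~\ref{thm:torus} with $M=1$ approximates each $Z(\zeta_s)$ to within
$\epsilon/4$ by an element of $\Gamma$ of height $O(\log(1/\epsilon))$.
Substituting the corresponding three words gives the result.
\qed \end{pf*}

\begin{pf*}{Proof of Corollary~\ref{cor:lift}.}
Apply Theorem~\ref{thm:torus} with $M=1$, $\zeta=1$, and $\epsilon=1/2$. We
obtain $s=u+wj\in\Gamma$ of height $O(\log 2b)$, with $u\ne 0$ and $w\ne 0$.
For a suitable constant $c$, the rational numbers $|u|^2$ and $b|w|^2$ are
units modulo every prime $N>(2b)^c$. By increasing $c$ we may also assume that
$N$ is as large as we please.

Let $G$ be the group of elements of norm $1$ in $\Lambda/N$. A solution of
$x^2+y^2=-b$ in $\FF_N$ gives an explicit isomorphism $G\cong SL_2(\FF_N)$. Let
$\TT=G\cap(\ZZ[i]/N)$, a cyclic group of order $N\pm 1$.
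Theorem~\ref{thm:torus}, with $M=N$, lifts any element of $\TT$ to an element of
$\Gamma$ of height $O(\log N)$. So it is enough to write $g$ efficiently as a
product of boundedly many elements of $\TT\cup\{s,s^{-1}\}$.

For $g'=u'+w'j\in G$ put $\theta(g')=|u'|^2$. We have
$sis^{-1}=(|u|^2-b|w|^2)i-2iuwj$. It follows that for $t=x+yi\in\TT$,
$$ \theta(sts^{-1})=1-4b|u|^2|w|^2y^2. $$
Each value is thus taken by at most four elements $t$. Let $S$ be the set of
products
$$ t_1\cdot sts^{-1}\cdot t_2, \qquad t_1,t,t_2\in\TT, \quad
\theta(sts^{-1})\ne 0,1. $$
Since
$$ t_1(u'+w'j)t_2=t_1t_2u'+t_1t_2^{-1}w'j, $$
the function $\theta$ is constant on double cosets of $\TT$. So an element of
$S$ determines $t$ up to four choices. For each choice, the components $u'$ and
$w'$ of $sts^{-1}$ are units, so $t_1t_2$ and $t_1t_2^{-1}$ are determined. This
leaves at most two pairs $(t_1,t_2)$. Therefore
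$$ |S|\ge(N-1)^2(N-9)/8\ge|G|/9. $$
The same steps, which need only square roots in $\FF_N$ and $\FF_{N^2}$, decide
efficiently whether an element of $G$ lies in $S$, and factor it if it does.

Every nontrivial irreducible complex representation of $G$ has dimension at
least $(N-1)/2$. By Gowers' theorem \cite[Thm.~3.3]{Gowers}, once $N$ is large,
any three subsets $S_1,S_2,S_3\subset G$ of density at least $1/9$ admit at
least $|S_1||S_2||S_3|/(2|G|)$ pairs $(g_1,g_2)\in S_1\times S_2$ with
$g_1g_2\in S_3$. Take $S_1=S_2=S$ and $S_3=gS^{-1}$. We see that for uniformly
random $g_1,g_2\in G$, the three elements $g_1$, $g_2$, and $(g_1g_2)^{-1}g$
all lie in $S$ with probability at least $1/1458$. Repeating until this happens
gives the factorization of $g$. If $\ell$ is odd, all the lifted factors are
congruent to $1$ modulo $2$, and so is their product.
\qed \end{pf*}

\begin{pf*}{Proof of Theorem~\ref{thm:LPS}.}
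The finitely many primes $N\le 2^c$ can be handled by exhaustive search. For
the others, we must write a given vertex $g$ as a short word in $\Sigma$. After
multiplying by an element of $\Sigma$ if necessary, we may assume that
$g\in PSL_2(\FF_N)$, and we choose a representative of norm $1$.
Corollary~\ref{cor:lift} with $b=1$ gives an element of $1+2\Lambda$ of norm
$\ell^{2k}$, with $k=O(\log N)$, whose image in $PGL_2(\FF_N)$ is $g$. By
\cite[\S 3]{LPS}, such an element is $\pm\ell^e$ times a unique reduced word in
$\Sigma$ of length $2k-2e$. The word is found one letter at a time, by trial
division by the elements of $\Sigma$.
\qed \end{pf*}

\begin{pf*}{Proof of Theorem~\ref{thm:KLPT}.}
Let $\cO_0\supset\Lambda$ be the maximal order with basis $1$, $i$, $(i+j)/2$,
$(1+ij)/2$. Suppose first that $\cO=\cO_0$.

We begin by replacing $I$ with an ideal of prime norm. The quadratic form
$\mathfrak q(x)=\Nrd(x)/\Nrd(I)$ on $I$ is integral, of discriminant $p^2$. For
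a prime $N\ne p$, the number of $x\in I$ with $\mathfrak q(x)=N$ is
$$ \frac{24(N+1)}{p-1}+O(\sqrt N), $$
with an absolute implied constant. Indeed, this number is an entry of the
Brandt matrix of index $N$, multiplied by the order of a unit group. That
matrix is self-adjoint for weights between $1$ and $12$, and its eigenvalues
other than $N+1$ have absolute value at most $2\sqrt N$. The main term is given
by the mass formula; see \cite{Gross} and \cite{Pizer}.

Take $Y=(2p)^{c'}$, where $c'>c$ is a large constant. Then there are
$\gg Y^2/(p\log Y)$ elements $x\in I$ for which $\mathfrak q(x)$ is a prime in
$[Y,2Y]$ congruent to $1$ modulo $4$. The vectors of an LLL-reduced basis
\cite{LLL} of $I$ have $\mathfrak q=O(p^2)$. In this basis the ellipsoid
$\mathfrak q\le 2Y$ lies in a coordinate box with $O(Y^2/p)$ lattice points.
Sampling from the box finds such an $x$ in an expected $O(\log p)$ attempts.
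The ideal $I'=I\br{x}/\Nrd(I)$ is integral, of prime norm $N=\mathfrak q(x)$.

Choose $\pi\in\ZZ[i]$ with $|\pi|^2=N$, and identify $\cO_0/N=\Lambda/N$ with
$M_2(\FF_N)$. The image of $I'$ consists of the matrices which kill a certain
line, and the image of $\pi$ has rank one. Let $g\in SL_2(\FF_N)$ carry that
line to the kernel of $\pi$. Corollary~\ref{cor:lift} lifts $g$ to an element
$\gamma\in\Gamma$ of height $k=O(\log p)$. Then $\alpha=\ell^k\pi\gamma$ lies in
$I'$ and has norm $N\ell^{2k}$. So $I'\br{\alpha}/N$ is an integral ideal of
norm $\ell^{2k}$, and it has the required form.

The general case follows as in \cite{KLPT}. The ideal $I_1=\cO_0\cO$ has left
order $\cO_0$ and right order $\cO$. By the case already treated, we can find
integral left $\cO_0$-ideals $J_1=I_1x_1$ and $J_2=I_1Ix_2$ whose norms are
powers of $\ell$ with exponents $O(\log p)$. Their product
$\br{J}_1J_2=\Nrd(I_1)\,\br{x}_1Ix_2$ is integral, and its norm is a power of
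$\ell$ with exponent $O(\log p)$. Conjugating by $\br{x}_1$ shows that
$x=\Nrd(I_1)\,x_2\br{x}_1$ has the stated property.
\qed \end{pf*}

\end{document}
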